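\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Span}{Span}

\title{The Linear Independence of Infinitely Many\\ Finite Zeta Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The finite zeta value $\fZ(k)$ is the sequence of residues of $B_{p-k}/k$
modulo the primes $p$. We prove the analogue of the Ball--Rivoal theorem for
these values: $1,\fZ(3),\dots,\fZ(K)$ span a rational vector space of dimension
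at least a constant times $\sqrt{K/\log K}$. There are infinitely many odd $k$
such that $p\nmid B_{p-k}$ on a set of primes of positive upper density, and
only a proportion $O(\log K/K)$ of the primes divide all of
$B_{p-3},\dots,B_{p-K}$. The results extend to generalized Bernoulli numbers.
\end{abstract}

\section{Introduction}\label{sect:intro}

For positive integers $s_1,\dots,s_r$ with $s_1>1$, the multiple zeta value
$\zeta(s_1,\dots,s_r)$ is the sum of $n_1^{-s_1}\cdots n_r^{-s_r}$ over
$n_1>\cdots>n_r>0$. Bowman and Bradley~\cite{BB} used the shuffle product to
show that the values obtained by inserting $m-2n$ twos into the string
$\{3,1\}^n$ in all possible ways add up to
\begin{equation}\label{BBsum}
   \frac{2\pi^{2m}}{(2m+2)!}\binom{m+1}{2n+1}.
\end{equation}
The cyclic insertion conjecture, which motivated their work, has since been
proved by Hirose and Sato~\cite{HS}. Such identities bound the span of the
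values from above. The opposite problem is to show that the values which resist
evaluation really are independent. Here the basic result is the theorem of Ball
and Rivoal~\cite{BR} that $\zeta(3),\zeta(5),\dots$ span an
infinite-dimensional space over $\Q$. Fischler~\cite{Fis} showed that the odd
zeta values up to $\zeta(K)$ span a space of dimension at least
$0.21\sqrt{K/\log K}$ for large $K$; see~\cite{FLSZ} for recent work on the
number of irrational values.

We study this problem for the finite multiple zeta values of Kaneko and
Zagier~\cite{KZ}. These are the elements
\[
   \zeta_\A(s_1,\dots,s_r):=\Bigl(\sum_{p>n_1>\cdots>n_r>0}
   n_1^{-s_1}\cdots n_r^{-s_r}\bmod p\Bigr)_p
   \quad\text{of the $\Q$-algebra}\quad
   \A:=\prod_p\F_p\Big/\bigoplus_p\F_p .
\]
They are conjectured to form an algebra isomorphic to that of the real values
modulo $\pi^2$. In agreement with this, Saito and Wakabayashi~\cite{SW} proved
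that the finite counterpart of the sum~(\ref{BBsum}) vanishes when $m>0$. The
role of $\zeta(k)$ is played by
\[
   \fZ(k):=\bigl(B_{p-k}/k \bmod p\bigr)_p ,\qquad k\ge 2,
\]
where $B_m$ is the $m$th Bernoulli number. This element is zero for even $k$,
and
\begin{equation}\label{double}
   \zeta_\A(s_1,s_2)=(-1)^{s_1}\binom{s_1+s_2}{s_1}\fZ(s_1+s_2);
\end{equation}
see~\cite[\S3]{Seki}. For odd $k\ge3$ it is expected that $\fZ(k)$ is
irrational, that is, outside the image of $\Q$ in $\A$. Even the assertion
$\fZ(k)\ne0$, which says that $p\nmid B_{p-k}$ for infinitely many $p$, was
until very recently unknown for every $k$~\cite{MS}. Seki~\cite[\S5]{Seki}
proposed proving it for at least one $k$, as a weak analogue of the Ball--Rivoal
theorem. Matsusaka~\cite{Mat} has now shown that one of $\fZ(3)$ and $\fZ(5)$ is
non-zero, and the preprint~\cite{NW} obtains infinitely many non-Wolstenholme
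primes, which is the statement $\fZ(3)\neq0$. We know of no earlier
unconditional result that applies to infinitely many $k$.

Our main result is the full analogue of the Ball--Rivoal theorem, with a lower
bound of the same order as Fischler's. There is an absolute constant $c>0$ such
that (see Theorem~\ref{thm:dim} of Section~\ref{sect:main})
\begin{equation}\label{main1}
   \dim_\Q\Span_\Q\bigl\{1,\fZ(3),\fZ(4),\dots,\fZ(K)\bigr\}
   \ge c\sqrt{\frac{K}{\log K}},\qquad K\ge3 .
\end{equation}
Thus infinitely many $\fZ(k)$ are irrational, and by~(\ref{double}) the finite
double zeta values alone span an infinite-dimensional space. A bound of this
order persists when the primes are restricted to any set of positive upper
density. It follows that for infinitely many odd $k$, the primes with
$p\nmid B_{p-k}$ have positive upper density (Corollary~\ref{cor:density}).

The method also applies to almost all primes. Following~\cite{Seki}, let
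$\eth_p$ be the least odd $k\ge3$ with $p\nmid B_{p-k}$. Seki proved that
$\eth_p\le(p-3)/2$ for $p\ge11$, and asked for a bound of the form $p^{1-\eta}$.
We show (see Theorem~\ref{thm:count} of Section~\ref{sect:main}) that
\begin{equation}\label{main2}
   \#\{5\le p\le x:\eth_p>K\}\le C\,\frac{\log K}{K}\,\frac{x}{\log x},
   \qquad 3\le K\le\sqrt x,
\end{equation}
with an absolute constant $C$. Both results are proved for the Bernoulli numbers
attached to an arbitrary periodic function, and for an arbitrary range
$J\le k\le K$. They do not settle whether $\fZ(k)\neq0$ for any one prescribed
value of $k$.

The idea is as follows. The Bernoulli polynomial $B_{p-1}(s)$ has degree less
than $p$. On the other hand, the residues of $B_{p-2},\dots,B_{p-K}$ determine
about $K$ of its Taylor coefficients modulo $p$ at each of the first $n$
integers. When $p$ is well below $Kn$, these data satisfy many linear relations.
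We find relations with small coefficients that hold for all the primes in a long
interval at once. Divisibility by these primes then takes the place of the
smallness of linear forms in the real case. Two ideas come from
Fischler~\cite{Fis} (see also~\cite{Mis} for Dirichlet $L$-values): the
auxiliary construction is made by the box principle, and its denominators grow
only logarithmically with the weight. Our zero estimate is a difference-equation
version of Shidlovskii's lemma~\cite{Shi}, and the last step is modelled on
Siegel's criterion for linear independence.

The paper is arranged as follows. Section~\ref{sect:bern} gives the local
expansions of Bernoulli polynomials modulo $p$. In Section~\ref{sect:forms} we
construct the linear forms, and establish their size and the congruences they
satisfy. Section~\ref{sect:zero} contains the zero estimate. The general forms
of~(\ref{main1}) and~(\ref{main2}) are stated and proved in
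Section~\ref{sect:main}.

\section{Bernoulli Polynomials Modulo a Prime}\label{sect:bern}

Throughout, $\chi:\Z\to\Z$ is a function of period $q\ge1$ that is not
identically zero. Constants depend only on $\chi$ unless we say otherwise. We
write $\Z_{(p)}$ for the ring of $p$-integral rational numbers, and $[z^m]f$ for
the coefficient of $z^m$ in $f$. Put
\[
   B_{m,\chi}(s):=q^{m-1}\sum_{r=1}^q\chi(r)B_m\Bigl(\frac{s+r}{q}\Bigr),
   \qquad B_{m,\chi}:=B_{m,\chi}(0),
\]
where $B_m(s)$ is the Bernoulli polynomial. For $\chi=1$ and $m\ne1$ we have
$B_{m,\chi}=B_m$. The usual identities for $B_m(s)$ give
\begin{align}
   B_{m,\chi}(s)&=\sum_{i=0}^m\binom mi B_{m-i,\chi}\,s^i,\label{taylor}\\
   B_{m,\chi}(s+q)-B_{m,\chi}(s)&=m\sum_{r=1}^q\chi(r)(s+r)^{m-1}.\label{diff}
\end{align}
By the von Staudt--Clausen theorem, $B_{m,\chi}\in\Z_{(p)}$ if $p\nmid q$ and
$0\le m\le p-2$.

Fix integers $2\le J\le K$ and indeterminates $X=(X_0,X_J,X_{J+1},\dots,X_K)$.
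For each non-negative multiple $\sigma$ of $q$, define
\begin{equation}\label{Phi}
   \Phi_\sigma(z):=X_0\sum_{t=1}^{\sigma}\frac{\chi(t)\,t}{(t+z)^2}
   -\sum_{k=J}^K X_k(-z)^{k-1}.
\end{equation}
This is a power series in $z$ whose coefficients are rational linear forms in
$X$. For a prime $p>K$ not dividing $q$, let
\[
   \beta_p:=(1,B_{p-J,\chi},B_{p-J-1,\chi},\dots,B_{p-K,\chi}).
\]

\begin{proposition}\label{prop:local}
Let $p>K$ be a prime not dividing $q$. There is a polynomial
$f_p\in\Z_{(p)}[s]$ of degree at most $(J-1)p$ such that
\[
   f_p(\sigma+z)\equiv\Phi_\sigma(z)\big|_{X=\beta_p}\pmod{(p,z^K)}
\]
for every multiple $\sigma$ of $q$ with $0\le\sigma<p$.
\end{proposition}

\begin{proof}
Let $g(s):=(B_{p-1,\chi}(s)-B_{p-1,\chi})/(p-1)$. By~(\ref{taylor}), $g$ lies in
$\Z_{(p)}[s]$ and has degree less than $p$. Since
$\binom{p-1}{i}\equiv(-1)^i\pmod p$, we also have
\[
   g(z)\equiv-\sum_{k=2}^K B_{p-k,\chi}(-z)^{k-1}\pmod{(p,z^K)}.
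\]
By~(\ref{diff}),
\[
   g(\sigma+z)=g(z)+\sum_{t=1}^\sigma\chi(t)(t+z)^{p-2}.
\]
Modulo $(p,z^K)$ we have $(t+z)^p\equiv t$ for every integer $t$. Hence
$(t+z)^{p-2}\equiv t/(t+z)^2$ for $0<t<p$, and
$(\sigma+z)^p-(\sigma+z)\equiv-z$. We may therefore take
\[
   f_p(s):=g(s)+\sum_{k=2}^{J-1}B_{p-k,\chi}\,(s^p-s)^{k-1}.\qedhere
\]
\end{proof}

\section{A Family of Linear Forms}\label{sect:forms}

In this section and the next we assume that $K\ge40q$. Let $n\ge K$ be an
integer, and put
\begin{equation}\label{params}
   a:=\Bigl\lfloor\frac{K}{40q}\Bigr\rfloor,\qquad b:=K-a,\qquad N:=2qn,
   \qquad W(s):=\binom{s}{N}^{2}.
\end{equation}
Then $a\ge K/(80q)$, $b\ge39qa$ and $a+1\le n/2$. The polynomial $W$ has degree
$2N$, with double zeros at $0,1,\dots,N-1$.

Let $\vec c=(c_{i,j})\in\Z^{an}$, where $0\le i<a$ and $0\le j<n$, and write
$|\vec c\,|:=\max|c_{i,j}|$. For every integer $l\ge1$ define the power series
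\begin{equation}\label{rho}
   \rho_l(\eps):=\sum_{i=0}^{a-1}\sum_{j=0}^{n-1}c_{i,j}\,
   [u^i]\Bigl(W(qj+ql+u+\eps)\,\Phi_{qj+ql}(u+\eps)\Bigr).
\end{equation}
Our linear forms in $X$ are
\[
   L_{l,m}:=[\eps^m]\rho_l(\eps),\qquad 1\le l\le n,\quad 0\le m<b.
\]
Explicitly,
\begin{equation}\label{Lexplicit}
   L_{l,m}=\sum_{i,j}c_{i,j}\binom{i+m}{i}\,
   [z^{i+m}]\Bigl(W(qj+ql+z)\,\Phi_{qj+ql}(z)\Bigr).
\end{equation}
In this sum we always have $qj+ql<N$ and $i+m<K$.

\subsection{Denominators}

Let $d_M$ be the least common multiple of $1,\dots,M$. By Chebyshev's estimate,
$\log d_M=O(M)$.

\begin{lemma}\label{lem:lcm}
Every product of at most $K$ distinct integers from $\{1,\dots,N\}$ divides
\[
   D_{N,K}:=\prod_{i=1}^K d_{\lfloor N/i\rfloor},
\]
and $\log D_{N,K}=O(N\log K)$.
\end{lemma}

\begin{proof}
A prime power $\ell^e$ divides at most $\min(K,\lfloor N/\ell^e\rfloor)$ of the
factors. This minimum is the number of $i\le K$ for which $\ell^e$ divides
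$d_{\lfloor N/i\rfloor}$. Summing over $e\ge1$ proves the divisibility. The
estimate follows from $\sum_{i\le K}N/i=O(N\log K)$.
\end{proof}

\begin{proposition}\label{prop:height}
There is a constant $C_1$ such that $h:=C_1\log K$ satisfies $h\ge4q$ and has
the following property. With $\Delta:=d_N^3D_{N,K}^4$, each form
$\Delta L_{l,m}$ has integer coefficients of absolute value at most
$|\vec c\,|\,e^{hn}$.
\end{proposition}

\begin{proof}
For $0\le\sigma<N$ we have
\[
   \binom{\sigma+z}{N}=\pm\,\nu z\prod_{t=1}^{\sigma}\Bigl(1+\frac zt\Bigr)
   \prod_{t=1}^{N-1-\sigma}\Bigl(1-\frac zt\Bigr),
   \qquad
   \nu:=\frac{\sigma!\,(N-1-\sigma)!}{N!}.
\]
Since $\nu=\int_0^1v^\sigma(1-v)^{N-1-\sigma}\,dv$, we have $0<\nu\le1$ and
$d_N\nu\in\Z$. For $1\le t\le\sigma$, multiplying $W(\sigma+z)$ by $t/(t+z)^2$
deletes the two factors $1+z/t$ and introduces a factor $1/t$.

Consequently $W(\sigma+z)$ and $W(\sigma+z)\,t/(t+z)^2$ are polynomials in $z$.
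They are respectively $\nu^2z^2$ and $\nu^2z^2/t$ times four products of the
form $\prod_{t'\in T}(1\pm z/t')$, with $T\subseteq\{1,\dots,N\}$. By
Lemma~\ref{lem:lcm}, their coefficients of degree at most $K$ become integers on
multiplication by $\Delta$. These coefficients are at most $(N+1)^4$ in absolute
value, because $\prod_{t'\le N}(1+1/t')=N+1$.

It now follows from~(\ref{Phi}) and~(\ref{Lexplicit}) that $\Delta L_{l,m}$ has
integer coefficients, bounded by
\[
   \Delta\cdot|\vec c\,|\cdot an\cdot2^K\cdot N\max|\chi|\cdot(N+1)^4 .
\]
As $a\le K\le n$ and $N=2qn$, this is at most $|\vec c\,|\exp(O(n\log K))$.
\end{proof}

\begin{remark}
The factor $W$ is there to remove the poles of $\Phi_\sigma$. Without it the
denominators would be of size $d_N^K$, and $h$ would be of order $K$. Everything
below depends on $h$ being much smaller than $a$.
\end{remark}

\subsection{Congruences}

\begin{proposition}\label{prop:cong}
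For each prime $p>hn$ there is a subgroup $\Lambda_p$ of $\Z^{an}$, of index at
most $p^{Jp}$, such that if $\vec c\in\Lambda_p$ then
\[
   L_{l,m}(\beta_p)\equiv0\pmod p,\qquad 1\le l\le n,\quad 0\le m<b.
\]
\end{proposition}

\begin{proof}
Note that $p>4qn=2N$. In particular $p>K$, $p\nmid q$ and $W\in\Z_{(p)}[s]$. For
a polynomial $f$, put
\[
   \vec c\,(f):=\sum_{i,j}c_{i,j}\,[u^i]f(qj+u).
\]
Let $\Lambda_p$ be the set of $\vec c$ such that $\vec c\,(s^e)\equiv0\pmod p$
for $0\le e<Jp$. This is a subgroup of index at most $p^{Jp}$.

Let $f_p$ be as in Proposition~\ref{prop:local}. The polynomial
\[
   F_{l,m}(s):=[\eps^m]\Bigl(W(s+ql+\eps)f_p(s+ql+\eps)\Bigr)\in\Z_{(p)}[s]
\]
has degree at most $2N+(J-1)p<Jp$. Hence $\vec c\,(F_{l,m})\equiv0\pmod p$ for
$\vec c\in\Lambda_p$. On the other hand,
\[
   \vec c\,(F_{l,m})=\sum_{i,j}c_{i,j}\binom{i+m}{i}
   [z^{i+m}]\Bigl(W(qj+ql+z)f_p(qj+ql+z)\Bigr).
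\]
Since $qj+ql<p$ and $i+m<K$, Proposition~\ref{prop:local} and~(\ref{Lexplicit})
show that this is congruent to $L_{l,m}(\beta_p)$ modulo $p$.
\end{proof}

\section{A Zero Estimate}\label{sect:zero}

The congruences are of use only if the forms do not vanish for trivial reasons.
This is ensured by the next result, which holds in characteristic zero.

\begin{proposition}\label{prop:zero}
If $\vec c\ne0$, then the forms $L_{l,m}$, for $1\le l\le n$ and $0\le m<b$,
have no common rational zero with $X_0=1$.
\end{proposition}

We first record a lemma on harmonic sums. For $i\ge0$, put
\[
   A_i(y):=(-1)^i(i+1)\sum_{r=1}^q\frac{\chi(r)}{(y+r)^{i+1}},\qquad
   A_i^*(y):=(-1)^{i+1}(i+1)\sum_{r=1}^q\frac{\chi(r)}{(y+r)^{i+2}}.
\]

\begin{lemma}\label{lem:indep}
Let $g_0,\dots,g_{a-1}$ be sequences of rational numbers with
$g_i(l+1)-g_i(l)=A_i(ql)$ for $l\ge1$. Suppose that
$R,R_0,\dots,R_{a-1}\in\Q(y)$ satisfy
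\[
   R(ql)+\sum_iR_i(ql)\,g_i(l)=0
\]
for all large $l$. Then $R=R_0=\cdots=R_{a-1}=0$.
\end{lemma}

\begin{proof}
Otherwise, choose a non-trivial relation with as few non-zero $R_i$ as possible.
At least one $R_i$ is non-zero, and we may assume that it equals $1$.
Subtracting the relation at $l$ from the relation at $l+1$ gives
\[
   R(y+q)-R(y)+\sum_iR_i(y+q)A_i(y)
   +\sum_i\bigl(R_i(y+q)-R_i(y)\bigr)g_i(l)=0,\qquad y=ql.
\]
This relation involves fewer of the $g_i$, so it is trivial. Thus every $R_i$ is
constant, and
\[
   R(y)-R(y+q)=\sum_iR_iA_i(y).
\]
Choose $r\in\{1,\dots,q\}$ with $\chi(r)\neq0$, and let $i$ be such that
$R_i=1$. Add up the coefficients of $(y-y_0)^{-i-1}$ in the Laurent expansions
at all the points $y_0\in-r+q\Z$. On the left the sum telescopes to $0$. On the
right it is $(-1)^i(i+1)\chi(r)\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:zero}]
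Specialize $X$ to a rational point with $X_0=1$, so that
$\rho_l\in\Q[[\eps]]$ for every $l\ge1$. Suppose, for a contradiction, that
\begin{equation}\label{vanish}
   \rho_l(\eps)\equiv0\pmod{\eps^b},\qquad 1\le l\le n.
\end{equation}

\smallskip\noindent\emph{Step 1: the shape of $\rho_l$.}
Put $\gamma_i(l):=[u^i]\Phi_{ql}(u+\eps)\in\Q[[\eps]]$, and write $y=ql+\eps$.
By~(\ref{Phi}) and the periodicity of $\chi$,
\begin{equation}\label{shift}
   \Phi_{ql+qj}(u+\eps)=\Phi_{ql}(u+\eps)
   +\sum_{t=1}^{qj}\chi(t)\,\frac{y+t-\eps}{(y+t+u)^2}.
\end{equation}
Taking $j=1$ and extracting the coefficient of $u^i$, we find that
\begin{equation}\label{gamma}
   \gamma_i(l+1)=\gamma_i(l)+A_i(y)+\eps A_i^*(y).
\end{equation}
If $j<n$ and $1\le t\le qj$, then $qj-t$ is a double zero of $W$. Therefore
$(y+t+u)^2$ divides $W(y+qj+u)$ in $\Q[y,u]$. Substituting~(\ref{shift})
into~(\ref{rho}) gives
\begin{equation}\label{shape}
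   \rho_l(\eps)=\sum_{i=0}^{a-1}P_i(y)\gamma_i(l)+U(y)+\eps U^*(y),
   \qquad l\ge1.
\end{equation}
Here $P_i,U,U^*\in\Q[y]$ are independent of $l$ and have degree at most $2N$,
and
\[
   P_i(y)=\sum_{i'\ge i}\sum_j c_{i',j}\,[u^{i'-i}]\,W(y+qj+u).
\]

\smallskip\noindent\emph{Step 2: $\rho_l(0)\neq0$ for infinitely many $l$.}
Let $i$ be the largest index for which some $c_{i,j}$ is non-zero. Then
$P_i=\sum_jc_{i,j}T^jW$, where $T$ is the shift $y\mapsto y+q$. Write
\[
   \sum_jc_{i,j}T^j=(T-1)^\mu w(T),\qquad w(1)\ne0,\quad \mu<n.
\]
The operator $w(T)$ preserves degrees, and $T-1$ lowers the degree of a
non-constant polynomial by exactly one. Hence $P_i$ has degree $2N-\mu$, and is
not zero. By~(\ref{gamma}), the sequences $\gamma_i(l)|_{\eps=0}$ satisfy the
hypothesis of Lemma~\ref{lem:indep}. The claim follows on putting $\eps=0$
in~(\ref{shape}).

\smallskip\noindent\emph{Step 3: a determinant and its degree.}
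For a column vector $E=(E_0,\dots,E_{a-1},E',E'')\in\Q(y)^{a+2}$ with no pole at
$y=ql$, put
\[
   \langle E\rangle_l:=\sum_iE_i(y)\gamma_i(l)+E'(y)+\eps E''(y)\in\Q[[\eps]],
   \qquad y=ql+\eps .
\]
Define $\tau E$ to be the vector with entries $E_i(y+q)$ for $0\le i<a$,
followed by
\[
   E'(y+q)+\sum_iE_i(y+q)A_i(y),\qquad E''(y+q)+\sum_iE_i(y+q)A_i^*(y).
\]
Let $Y:=(P_0,\dots,P_{a-1},U,U^*)$. The vectors $\tau^kY$ have poles only at
negative integers. By~(\ref{gamma}) and~(\ref{shape}),
\begin{equation}\label{iterate}
   \langle\tau^kY\rangle_l=\rho_{l+k}(\eps),\qquad k\ge0,\quad l\ge1.
\end{equation}

Let $r$ be the largest integer such that $Y,\tau Y,\dots,\tau^{r-1}Y$ are
linearly independent over $\Q(y)$, and let $V$ be their span. Then
$1\le r\le a+2$. The map $\tau$ is additive and satisfies
$\tau(R\,E)=R(y+q)\,\tau E$ for $R\in\Q(y)$. Hence $V$ is stable under $\tau$,
and contains every $\tau^kY$.

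Choose a non-zero $r\times r$ minor $\Omega(y)$ of the matrix with columns
$Y,\dots,\tau^{r-1}Y$. The first $a$ rows of this matrix consist of polynomials
of degree at most $2N$. After multiplication by
$\prod_{t=1}^{q(a+1)}(y+t)^{a+1}$, the last two rows consist of polynomials of
degree at most $2N+q(a+1)^2$. So the number of positive zeros of $\Omega$,
counted with multiplicity, is at most
\begin{equation}\label{degree}
   2N(a+2)+2q(a+1)^2\le6qn(a+2)\le18\,qan .
\end{equation}

\smallskip\noindent\emph{Step 4: the zeros of the determinant.}
Fix $l$ with $1\le l\le n-r+1$, and let $\mathcal O$ be the ring of rational
functions with no pole at $ql$. Since $\mathcal O$ is a principal ideal domain,
$V\cap\mathcal O^{a+2}$ is a free $\mathcal O$-module of rank $r$. Let
$E^{(1)},\dots,E^{(r)}$ be a basis. The map $E\mapsto\langle E\rangle_l$ is
$\mathcal O$-linear, where $\mathcal O$ acts on $\Q[[\eps]]$ through
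$y=ql+\eps$.

At least one $\langle E^{(\nu)}\rangle_l$ is a unit of $\Q[[\eps]]$. Indeed,
every $\tau^kY$ is an $\mathcal O$-linear combination of the $E^{(\nu)}$. If
none were a unit, then~(\ref{iterate}) would give $\rho_{l+k}(0)=0$ for all
$k\ge0$, contrary to Step~2.

Write $(Y,\dots,\tau^{r-1}Y)=(E^{(1)},\dots,E^{(r)})\,M$, with $M$ an
$r\times r$ matrix over $\mathcal O$. By~(\ref{iterate}) and~(\ref{vanish}),
\[
   \bigl(\langle E^{(1)}\rangle_l,\dots,\langle E^{(r)}\rangle_l\bigr)\,M(ql+\eps)
   =(\rho_l,\dots,\rho_{l+r-1})\equiv0\pmod{\eps^b}.
\]
Multiplying by the adjugate of $M$ and using the unit entry, we obtain
$\det M(ql+\eps)\equiv0\pmod{\eps^b}$. As $\Omega$ is a multiple of $\det M$ in
$\mathcal O$, it has a zero of order at least $b$ at $y=ql$.

Letting $l$ vary, we see that the number of positive zeros of $\Omega$ is at
least
\[
   b\,(n-r+1)\ge b\,(n-a-1)\ge39qa\cdot\frac n2>18\,qan .
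\]
This contradicts~(\ref{degree}).
\end{proof}

\section{Linear Independence in $\A$}\label{sect:main}

For an infinite set $P$ of primes, let
$\A_P:=\prod_{p\in P}\F_p\big/\bigoplus_{p\in P}\F_p$, and define
\[
   \beta_\chi(k):=(B_{p-k,\chi}\bmod p)_{p\in P}\in\A_P,\qquad k\ge2.
\]
When $\chi=1$ and $P$ is the set of all primes, $\beta_\chi(k)=k\,\fZ(k)$. By
the prime number theorem, the upper density of $P$ among the primes is
\[
   \delta(P):=\limsup_{x\to\infty}\frac1x\sum_{p\in P,\ p\le x}\log p .
\]

\begin{theorem}\label{thm:dim}
There is a constant $c=c(\chi)>0$ such that, for all integers $2\le J\le K$ and
every set $P$ of primes with $\delta(P)>0$, we have in $\A_P$
\[
   \dim_\Q\Span_\Q\bigl\{1,\beta_\chi(J),\beta_\chi(J+1),\dots,\beta_\chi(K)\bigr\}
   \ge c\,\sqrt{\frac{\delta(P)\,K}{J\log K}} .
\]
\end{theorem}

\begin{theorem}\label{thm:count}
There is a constant $C=C(\chi)$ with the following property. Let $2\le J\le K$
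be integers, and let $x\ge K^2$. Then the number of primes $p\nmid q$ with
$K<p\le x$ and
\[
   B_{p-J,\chi}\equiv B_{p-J-1,\chi}\equiv\cdots\equiv B_{p-K,\chi}\equiv0\pmod p
\]
is at most
\[
   C\,\frac{J\log K}{K}\,\frac{x}{\log x}.
\]
\end{theorem}

\begin{example}
With $\chi=1$ and $J=3$, the theorems give~(\ref{main1}) and~(\ref{main2}). In
particular, if $f(p)\to\infty$, however slowly, then $\eth_p\le f(p)$ on a set
of primes of density one. Summing~(\ref{main2}) over dyadic intervals also shows
that, for $0<\eta\le1/2$, we have $\eth_p\le p^\eta$ for all but
$O_\eta(x^{1-\eta})$ of the primes $p\le x$.
\end{example}

\begin{example}
Let $\chi$ be the non-trivial character modulo $4$. Then
$B_{m+1,\chi}=-(m+1)E_m/2$, where $E_m$ is the $m$th Euler number. Hence
infinitely many of the elements $(E_{p-k}\bmod p)_p$, with $k$ odd, are linearly
independent over $\Q$. For an arbitrary Dirichlet character $\psi$, we may take
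for $\chi$ the trace of $\psi$ down to $\Q$. Theorem~\ref{thm:count} then bounds
the number of primes $p$ such that $B_{p-k,\psi}\in p\,\Z_{(p)}[\psi]$ for all
$J\le k\le K$.
\end{example}

\begin{corollary}\label{cor:density}
Let $\mathcal K$ be the set of odd $k\ge3$ for which the primes with
$p\nmid B_{p-k}$ have positive upper density. There are absolute constants
$c',C'>0$ such that
\[
   \#\{k\in\mathcal K:k\le K\}\ge c'\sqrt{K/\log K}-1\qquad(K\ge3),
\]
and $\mathcal K$ meets the interval $[J,\,C'J\log J]$ for every $J\ge3$.
\end{corollary}

\begin{proof}
Given $J$ and $K$, let $P$ be the set of primes $p>K+1$ which divide $B_{p-k}$
for every $k\in[J,K]$ outside $\mathcal K$. The complement of $P$ is a finite
union of sets of density zero, so $\delta(P)=1$. In $\A_P$, the space in
Theorem~\ref{thm:dim} has dimension at most $1+\#(\mathcal K\cap[J,K])$. For the
first assertion take $J=3$. For the second take $K=\lfloor C'J\log J\rfloor$,
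with $C'$ large enough to make the lower bound exceed $1$.
\end{proof}

\begin{remark}
Let $k$ be odd with $3\le k\le p-2$, and let $\omega$ be the Teichm\"uller
character. If $p\nmid B_{p-k}$, then the $p$-adic zeta value
$L_p(k,\omega^{1-k})$ is a unit. By Herbrand's theorem, the
$\omega^k$-component of the $p$-part of the class group of $\Q(\mu_p)$ is then
trivial; see~\cite[Chapters 5 and 6]{Was}. For each $k\in\mathcal K$, both
conclusions therefore hold on a set of primes of positive upper density.
\end{remark}

Both theorems are trivial for $K<40q$ if $c$ is small and $C$ is large, since
the dimension is at least $1$ and $\pi(x)=O(x/\log x)$. From now on we assume
that $K\ge40q$, and take $a$ and $h$ as in~(\ref{params}) and
Proposition~\ref{prop:height}. The following lemma combines the work of the last
two sections.

\begin{lemma}\label{lem:forms}
Let $n\ge K$, let $\mathcal P$ be a set of primes $p$ with $hn<p\le x$, and put
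$G:=\sum_{p\in\mathcal P}\log p$. There is a finite family of linear forms in
$X$ with integer coefficients such that:
\begin{enumerate}
\item[(i)] all coefficients have absolute value at most $H$, where
$\log H=hn+JxG/(an)$;
\item[(ii)] every form vanishes modulo $p$ at $\beta_p$, for every
$p\in\mathcal P$;
\item[(iii)] the forms have no common rational zero with $X_0=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:cong}, the subgroup
$\Lambda:=\bigcap_{p\in\mathcal P}\Lambda_p$ of $\Z^{an}$ has index
$I\le e^{JxG}$. The box $\{0,1,\dots,\lfloor I^{1/(an)}\rfloor\}^{an}$ has more
than $I$ points, so two of them are congruent modulo $\Lambda$. Their difference
is a non-zero vector $\vec c\in\Lambda$ with $|\vec c\,|\le e^{JxG/(an)}$. The
corresponding forms $\Delta L_{l,m}$ satisfy (i), (ii) and (iii), by
Propositions~\ref{prop:height}, \ref{prop:cong} and~\ref{prop:zero}
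respectively.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
Let $D$ be the dimension in question, and put
\[
   \delta:=\delta(P),\qquad \kappa:=\sqrt{\frac{\delta a}{Jh}} .
\]
Since $a\ge K/(80q)$ and $h=C_1\log K$, it suffices to prove that
$D\ge\kappa/3$. This is clear if $\kappa<2$, so suppose that $\kappa\ge2$.

Let $x$ tend to infinity along a sequence for which
$\sum_{p\in P,\,p\le x}\log p=(\delta+o(1))x$. The terms $o(1)$ and $O(1)$ below
refer to this limit, with $\chi$, $J$, $K$ and $P$ fixed. Apply
Lemma~\ref{lem:forms} with
\[
   n:=\Bigl\lfloor\frac{\delta x}{h\kappa}\Bigr\rfloor,\qquad
   \mathcal P:=\{p\in P:hn<p\le x\}.
\]
As $hn\le\delta x/2$, the prime number theorem gives $G\ge(1/2-o(1))\,\delta x$.
Hence
\begin{equation}\label{ratio}
   \frac{\log H}{G}=\frac{hn}{G}+\frac{Jx}{an}
   \le\frac{2+o(1)}{\kappa}+(1+o(1))\frac{Jh\kappa}{\delta a}
   =\frac{3+o(1)}{\kappa}.
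\end{equation}

Choose a basis $\eta_0=1,\eta_1,\dots,\eta_{D-1}$ of the span, and fix a
representative sequence for each $\eta_\nu$. Write
$\beta_\chi(k)=\sum_\nu m_{k,\nu}\eta_\nu$ with $m_{k,\nu}\in\Q$. In the forms
of Lemma~\ref{lem:forms}, substitute $X_0=Y_0$ and $X_k=\sum_\nu m_{k,\nu}Y_\nu$,
and multiply by a common denominator of the $m_{k,\nu}$. This gives forms in
$Y_0,\dots,Y_{D-1}$ with integer coefficients of size $O(H)$. The relations
defining the $m_{k,\nu}$ hold at all but finitely many primes of $P$. Therefore,
once $x$ is large, the new forms vanish at the $p$th component of
$(1,\eta_1,\dots,\eta_{D-1})$ for every $p\in\mathcal P$.

By (iii), the new forms have no common rational zero with $Y_0=1$. So $Y_0$
belongs to their span over $\Q$. Choose among them a basis of this span, say of
$r\le D$ forms, and let $\Theta$ be a non-zero $r\times r$ minor of its
coefficient matrix. By Cramer's rule, $\Theta Y_0$ is an integer combination of
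these $r$ forms. It follows that every $p\in\mathcal P$ divides the non-zero
integer $\Theta$, and hence
\[
   G\le\log|\Theta|\le D\log H+O(1).
\]
Dividing by $G$, which tends to infinity, and using~(\ref{ratio}), we obtain
$1\le3D/\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $\mathcal E$ be the set of primes to be counted, and put
$n:=\lceil2Jx/a\rceil$. Since $x\ge K^2$, we have $K\le n\le3Jx/a$. Apply
Lemma~\ref{lem:forms} to $\mathcal P:=\{p\in\mathcal E:p>hn\}$.

By (iii), one of the forms does not vanish at $(1,0,\dots,0)$, so its
coefficient of $X_0$ is a non-zero integer. For $p\in\mathcal P$ we have
$\beta_p\equiv(1,0,\dots,0)\pmod p$, and by (ii) this integer is divisible by
$p$. Thus (i) gives
\[
   G\le hn+\frac{JxG}{an}\le hn+\frac G2,
\]
so that $G\le2hn$. Since $\sum_{p\le y}\log p\le2y$ for all $y>0$, we conclude
that
\[
   \sum_{p\in\mathcal E}\log p\le4hn\le\frac{12\,hJx}{a}
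   =O\Bigl(\frac{J\log K}{K}\,x\Bigr).
\]
Finally, $x/K\ge\sqrt x$. Hence there are $O(x/(K\log x))$ primes up to $x/K$,
and every larger prime satisfies $\log p\ge\frac12\log x$. The theorem follows.
\end{proof}

\end{document}
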